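\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title[Chaos for the Euler equation on a closed surface]{Chaos and all-time desingularization of vortices for the incompressible Euler equation on a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional incompressible Euler equation contains Smale horseshoes. This holds on the round sphere, on every flat torus, on every closed oriented surface of genus at least two, and for generic metrics in genus zero and one. On a negatively curved surface the equation contains an Anosov flow. The solutions have bounded velocity, conserve energy, and are classical away from finitely many small vortex sheets. On any closed oriented surface, we also desingularize an arbitrary configuration of point vortices of one sign by cores that keep their size and obey the point vortex law, up to a small error, for all time. The proofs use rapidly spinning cores whose deformation modes are all hyperbolic, so that they move on exact finite-dimensional invariant manifolds.
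\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

\subsection{Background and notations}

Much of our picture of two-dimensional ideal fluids comes from finite-dimensional models, above all from point vortices. Desingularization is the task of finding the motions of such a model inside the Euler equation. Concentrated vorticity follows point vortices on bounded time intervals \cite{MP,DDMW}, and for times of order $|\ln\varepsilon|$ if the cores have size $\varepsilon$ \cite{BM}. For nearly radial cores in a planar domain, concentration for all time has recently been obtained in a trapping regime \cite{CW}. Many rigidly moving configurations have been desingularized as well. In particular, Cao, Li and Wang \cite{CLW} constructed rotating vortex pairs on the sphere, stable under odd perturbations, and asked how the metric and the topology of a surface enter the problem. Their paper is our starting point.

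KAM methods have since produced periodic vortex patches near periodic point vortex orbits \cite{HHM,HHR}, and quasi-periodic patches are also known \cite{BHM}. All these motions are regular. The models themselves are chaotic: four point vortices are not integrable \cite{Zi}, and an infinitesimal dipole moves along geodesics \cite{Ki,BK}. This leads to two questions.
\begin{itemize}
\item[(Q1)] Does the two-dimensional Euler equation, as a dynamical system on velocity fields of finite energy, have chaotic invariant sets?
\item[(Q2)] Can vortices keep their size and obey the point vortex law forever, when their motion is not assumed to be rigid, periodic or quasi-periodic?
\end{itemize}
Question (Q1) concerns the evolution of the velocity field, not the paths of particles in a given field. Torres de Lizaur \cite{To} found chaotic invariant sets of smooth solutions on specially constructed manifolds of high dimension. To our knowledge, no example was known on a surface. The obstacle is common to both questions. A vortex core usually has infinitely many neutral modes of oscillation, and an irregular motion excites them for an infinite time.

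We answer (Q1), and (Q2) for vortices of one sign, in the class of piecewise classical solutions. The following notation is used throughout.
\begin{itemize}
\item $M$ is a smooth, closed, connected, oriented Riemannian surface, with area element $d\sigma$, distance $d$ and geodesic disks $B_r(x)$. The clockwise rotation by $\pi/2$ is denoted by $J$, and the $L^2$ product by $\langle\cdot,\cdot\rangle$.
\item $G$ is the symmetric Green function of mean zero, $-\Delta_xG(x,y)=\delta_y-1/|M|$, and $\mathcal G\omega=\int G(\cdot,y)\,d\omega(y)$. The Robin function is
\[R(x)=\lim_{y\to x}\Big(G(x,y)+\frac1{2\pi}\ln d(x,y)\Big).\]
\item $\mathfrak h$ is the finite-dimensional space of harmonic vector fields. For $\alpha\in\mathfrak h$ and $x\in M$, the function $\psi_{\alpha,x}$ is defined near $x$ by $J\nabla\psi_{\alpha,x}=\alpha$ and $\psi_{\alpha,x}(x)=0$.
\item $\T=\R/2\pi\mathbb Z$ and $\tau=e^{i\theta}$. A function $w:\T\to\C$ has Fourier series $\sum w_m\tau^m$.
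\end{itemize}

\subsection{Euler equation on a closed surface}

The velocity $u$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\partial_tu+\nabla_uu=-\nabla P,\qquad \operatorname{div}u=0.
\end{equation}
A divergence-free field is determined by its vorticity $\omega$ and its harmonic part $h\in\mathfrak h$:
\[u=J\nabla\mathcal G\omega+h,\qquad E(u):=\frac12\|u\|_{L^2}^2=\frac12\int\mathcal G\omega\,d\omega+\frac12\|h\|_{L^2}^2.\]

\begin{definition}
A \emph{piecewise classical solution} is a field $u$ together with finitely many disjoint simple closed curves, of class $C^2$ in space and time, such that:
\begin{itemize}
\item[(i)] off the curves, $u$ solves \eqref{euler} and is $C^1$ up to each side;
\item[(ii)] on both sides, the normal component of $u$ equals the normal speed of the curve;
\item[(iii)] the pressure is continuous.
\end{itemize}
\end{definition}

The curves are vortex sheets. Such a solution is a weak solution of \eqref{euler} with bounded velocity. Multiplying by $u$ and integrating over each moving region shows that it conserves $E$.

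\subsection{Point vortices and neutral eddies}

Point vortices $x_1,\dots,x_N$ with circulations $\kappa_j\ne0$ are accompanied by the uniform vorticity $-\bar\omega$, where $\bar\omega=\sum\kappa_j/|M|$. They are coupled to the harmonic part (see \cite{BK,GGK}):
\begin{equation}\label{pv}
\begin{cases}
\displaystyle\dot x_j=h(x_j)+\sum_{i\ne j}\kappa_iJ\nabla_xG(x_j,x_i)+\frac{\kappa_j}2J\nabla R(x_j),\\
\displaystyle\langle\dot h,\alpha\rangle=\sum_j\kappa_jJ\dot x_j\cdot\alpha(x_j)-\bar\omega\langle Jh,\alpha\rangle\qquad\forall\,\alpha\in\mathfrak h.
\end{cases}
\end{equation}
This system conserves
\[\mathcal H(x,h)=\sum_{i<j}\kappa_i\kappa_jG(x_i,x_j)+\frac12\sum_j\kappa_j^2R(x_j)+\frac12\|h\|_{L^2}^2.\]

Our second model describes a small eddy with zero circulation. Let $\Gamma$ be a finite group of orientation-preserving isometries of $M$, and let $A$ be the finite set of points with nontrivial stabilizer. Choose nonzero numbers $\kappa_a$, $a\in A$, which are constant on $\Gamma$-orbits and have sum zero. Put
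\[u_*=\sum_{a\in A}\kappa_aJ\nabla G(\cdot,a),\qquad Q=(M\setminus A)/\Gamma.\]
The vortices at $A$ are held at rest by symmetry. The model is Newton's equation on $Q$,
\begin{equation}\label{newton}
\dot x=q,\qquad \frac{Dq}{dt}=\frac12\nabla|u_*|^2,\qquad\text{with energy}\quad H(x,q)=\frac12|q|^2-\frac12|u_*(x)|^2.
\end{equation}
If $\Gamma$ is trivial, then $Q=M$, $u_*=0$, and \eqref{newton} is the geodesic flow.

\subsection{Main results}

By an \emph{Euler subsystem} we mean a compact set $\mathcal K$ of vector fields in $L^2(M)$, with a continuous flow $S_t$ on $\mathcal K$, such that every orbit $t\mapsto S_tu_0$ is a piecewise classical solution on $\R$. The first theorem answers (Q1).

\begin{theorem}[Chaos]\label{thmc}
\leavevmode
\begin{itemize}
\item[(i)] Let $M$ be the round sphere, a flat torus, or a surface whose geodesic flow has positive topological entropy. Then there is an Euler subsystem conjugate to a suspension of the full shift on two symbols. In particular, it has positive topological entropy, a dense orbit, and a dense set of periodic orbits.
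\item[(ii)] Let $M$ have negative curvature, and let $\delta>0$. Then there is an Euler subsystem conjugate to an Anosov flow on the unit tangent bundle. For every unit-speed geodesic $c:\R\to M$, it contains an orbit whose vorticity is supported in $B_\delta(c(\vartheta(t)))$ for all $t\in\R$, where $\vartheta$ is an increasing homeomorphism of $\R$.
\end{itemize}
\end{theorem}

\begin{remark}
The geodesic flow has positive entropy for every metric if the genus is at least two \cite{Din}. On any closed surface it has positive entropy for a $C^2$-open and dense set of smooth metrics \cite{Con}.
\end{remark}

Theorem \ref{thmc} follows from the next result. It says that a small perturbation of \eqref{newton} sits exactly inside the Euler equation.

\begin{theorem}[Exact reduction]\label{thmr}
Let $\Gamma$ and $\kappa_a$ be as above. Let $U\Subset TQ$ be open, $k\ge2$ and $\delta>0$. Then there are a vector field $F$ and a function $\widetilde H$ on $U$, and a continuous injection $\iota:U\to L^2(M)$, with the following properties.
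\begin{itemize}
\item[(i)] $F$ and $\widetilde H$ are $\delta$-close in $C^k(U)$ to the vector field and the energy in \eqref{newton}, and $\widetilde H$ is a first integral of $F$.
\item[(ii)] $\iota$ maps every integral curve of $F$ to a piecewise classical solution.
\item[(iii)] The vorticity of $\iota(x,q)$ is supported in the $\delta$-neighborhood of the union of $A$ and the $\Gamma$-orbit $x$.
\end{itemize}
\end{theorem}

The last theorem concerns (Q2). It requires no symmetry, nondegeneracy or nonresonance, and no value of $\varepsilon$ is excluded.

\begin{theorem}[Desingularization for all time]\label{thmd}
Fix nonzero numbers $\kappa_1,\dots,\kappa_N$ of one sign, distinct points $x_1^0,\dots,x_N^0\in M$, and $h^0\in\mathfrak h$. There is $C>0$ such that, for every small $\varepsilon>0$, there exist a piecewise classical solution $u$ on $\R$ and a $C^1$ curve $(x(t),\tilde h(t))$ in $M^N\times\mathfrak h$, starting at $(x^0,h^0)$, with the following properties for all $t\in\R$.
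\begin{itemize}
\item[(i)] The vorticity of $u(t)$ is $\sum_j\omega_j(t)-\bar\omega\,d\sigma$. The measure $\omega_j(t)$ has mass $\kappa_j$ and total variation at most $C$, and it is supported in $B_{C\varepsilon}(x_j(t))$.
\item[(ii)] The points $x_j(t)$ are at least $1/C$ apart, and the harmonic part of $u(t)$ is within $C\varepsilon$ of $\tilde h(t)$.
\item[(iii)] $(x,\tilde h)$ satisfies each equation in \eqref{pv} with an error of at most $C\varepsilon$.
\end{itemize}
For circulations of arbitrary signs and any $d_0>0$, the same holds, with $C$ depending on $d_0$, on an open interval containing $0$ which can only end after two of the $x_j$ have come within distance $d_0$.
\end{theorem}

\begin{remark}
By Gronwall's inequality, $(x,\tilde h)$ converges locally uniformly in time to the solution of \eqref{pv}. We do not claim that it stays near one fixed solution forever. Also, Theorem \ref{thmd} constructs particular solutions. It does not describe all concentrated data.
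\end{remark}

\begin{remark}
The vortex sheets are essential to the method. We do not decide whether Theorem \ref{thmc} holds for solutions with bounded vorticity.
\end{remark}

The proofs turn the Kelvin--Helmholtz instability to advantage. Each core is a disk in very fast rigid rotation, bounded by a sheet that cancels all, or nearly all, of its circulation. Its deformation modes $m\ge2$ have growth rates proportional to $\pm\sqrt{m^2-1}$. Since none of them is neutral, the equation for the shape has a bounded solution under any slow forcing, however irregular. Only the position and the momentum of the core remain free, and it moves much like a small rigid body (compare \cite{GLS}).

Several ingredients have a history. The ellipticity of the vortex sheet equation was exploited by Duchon and Robert \cite{DR}, Lebeau \cite{Le} and Wu \cite{Wu}. The spectrum of circular sheets goes back to Michalke and Timme \cite{MT}. Cao, Qin and Zou \cite{CQZ} used small sheets to desingularize rigidly moving point vortices. Invariant manifolds for elliptic equations are due to Kirchg\"assner \cite{Kir} and Mielke \cite{Mi}, and we solve the invariance equation in Sobolev spaces in the spirit of Sacker \cite{Sa}.

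Section \ref{sec2} collects the tools, and Section \ref{sec3} derives the equations for spinning cores. Theorems \ref{thmr}, \ref{thmc} and \ref{thmd} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}, in that order.

\section{Preliminaries}\label{sec2}

We call a unit vector $e\in T_XM$ a \emph{frame} at $X$. It identifies $T_XM$ with $\C$, and $J$ with multiplication by $-i$.

\begin{lemma}\label{chart}
There are orientation-preserving conformal charts $\varphi_e$, defined on a fixed disk about $0\in\C$ and smooth in $e$, such that:
\begin{itemize}
\item[(i)] $\varphi_e(0)=X$, $d\varphi_e(0)1=e$, and the metric is $\rho_e(z)|dz|^2$ with $\rho_e=1+O(|z|^2)$;
\item[(ii)] rotating $e$ rotates the chart, and the family is equivariant under orientation-preserving isometries;
\item[(iii)] if $e(t)$ is parallel and $\dot X=Ve$, then $\partial_t\varphi_{e(t)}(z)=d\varphi_e(z)\big(V+O(|z|^2|V|)\big)$;
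\item[(iv)] $G(\varphi_e(z),\varphi_e(z'))=-\frac1{2\pi}\ln|z-z'|+G_e(z,z')$, where $G_e$ is smooth and $\nabla_zG_e(0,0)=\frac12\nabla R(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi_e$ be a M\"obius map followed by the uniformizing covering of $M$. Precomposition with $z/(1-bz)$ adds $2b$ to $\partial_z\ln\rho(0)$. Hence exactly one such chart satisfies (i), and uniqueness gives (ii).

The vector field $\partial_t\varphi_e$ has zero covariant derivative at $z=0$, because the frame is parallel. The Christoffel symbols vanish there, so (iii) follows.

Finally, $(\Delta_z+\Delta_{z'})G_e=(\rho_e(z)+\rho_e(z'))/|M|$, so $G_e$ is smooth. It is symmetric, and $R(\varphi_e(z))=G_e(z,z)+\frac1{4\pi}\ln\rho_e(z)$. This proves (iv).
\end{proof}

\begin{lemma}\label{cauchy}
For $Y$ near $\tau$ in $H^5(\T;\C)$, the operator
\[\mathcal C[Y]f(\theta)=\mathrm{p.v.}\int_\T\frac{f(\theta')\,d\theta'}{Y(\theta)-Y(\theta')}\]
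is bounded on $H^4(\T;\C)$ and depends holomorphically on $Y$.
\end{lemma}

\begin{proof}
The quotient $(Y(\theta)-Y(\theta'))/(\tau-\tau')$ is close to $1$ in $C^1(\T^2)$ and is linear in $Y$. A kernel $a(\theta,\theta')/(\tau-\tau')$ defines an operator on $L^2$ of norm at most $C\|a\|_{C^1}$, by the boundedness of the Hilbert transform. This proves the assertion on $L^2$. Now apply four times the identity $\partial_\theta\mathcal C[Y]f=Y_\theta\,\mathcal C[Y]\partial_\theta(f/Y_\theta)$.
\end{proof}

Let $\X\subset H^5(\T;\C)$ and $\Y\subset H^4(\T;\C)$ consist of the functions having only modes $|m|\ge2$. Let $L$ be the real-linear operator acting on each pair $(v_m,\overline{v_{-m}})$ by
\begin{equation}\label{Lm}
L_m=\frac i2\begin{pmatrix}-(m-1)&-(m-1)\\ m+1&-(m-1)\end{pmatrix}.
\end{equation}
The eigenvalues and eigenvectors are
\[\lambda_m^\pm=-\frac i2(m-1)\pm\frac12\sqrt{m^2-1},\qquad \big(\sqrt{m-1},\,\pm i\sqrt{m+1}\big).\]
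For $m\ge2$ these bases have bounded condition number, and $|\operatorname{Re}\lambda_m^\pm|\ge m/4$. In particular, $L:\X\to\Y$ is an isomorphism.

We shall meet systems of the form
\begin{equation}\label{sys}
\frac{d\xi}{ds}=\mu f(\xi,v),\qquad \frac{dv}{ds}=Lv+\mu g(\xi,v),
\end{equation}
where $\xi$ lies in a finite-dimensional Riemannian manifold $B$, $v\in\X^N$, and $g$ takes values in $\Y^N$.

\begin{lemma}\label{graph}
Let $K\subset B$ be compact and let $\ell>\frac12\dim B+1$ be an integer. Suppose that $f$ and $g$ are smooth for $\|v\|_{\X^N}<1$, vanish for $\xi\notin K$, and have derivatives of order at most $\ell+1$ bounded by $C_0$. If $\mu>0$ is small in terms of $K,\ell,C_0$, then there is $W\in H^\ell(B;\X^N)$, supported in $K$, such that
\begin{equation}\label{inv}
\mu\,DW\,f(\cdot,W)=LW+\mu g(\cdot,W),
\end{equation}
\begin{equation}\label{West}
\|W_j\|_{H^\ell(B;\X)}\le C\mu\|g_j(\cdot,W)\|_{H^\ell(B;\Y)}\le C'\mu,\qquad j=1,\dots,N.
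\end{equation}
Thus the graph of $W$ is filled by solutions of \eqref{sys}. The map $W$ is equivariant under every symmetry of $(f,g)$ that acts on $v$ by an isometry commuting with $L$. The same holds if, in some factors, only the modes divisible by a given integer are kept.
\end{lemma}

\begin{proof}
Let $a\in H^\ell$ be a vector field supported in $K$, with flow $\Phi_s$. By the usual energy estimate for transport equations, composition with $\Phi_s$ has norm at most $\exp(C\|a\|_{H^\ell}|s|)$ on $L^2$ and on $H^\ell$. Assume that $C\|a\|_{H^\ell}\le1/4$. For $\lambda=\lambda_m^\pm$, the scalar equation $a\cdot\nabla y-\lambda y=b$ then has the unique solution
\[y=-\int_0^{\pm\infty}e^{-\lambda s}\,b\circ\Phi_s\,ds,\qquad \|y\|_{H^n}\le\frac8m\|b\|_{H^n}\quad(n=0,\ell).\]
If $b$ is supported in $K$, so is $y$. Diagonalizing $L_m$ and summing squares over $m$, we solve $DW\,a-LW=b$ with
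\begin{equation}\label{lin}
\|W\|_{H^n(B;\X)}\le C\|b\|_{H^n(B;\Y)}\qquad(n=0,\ell).
\end{equation}
The factor $1/m$ has recovered the derivative in $\theta$ which $g$ loses.

Set $W^0=0$ and define
\[\mu\,DW^{n+1}f(\cdot,W^n)-LW^{n+1}=\mu g(\cdot,W^n).\]
By \eqref{lin} and the composition estimate in $H^\ell$, we get $\|W^n\|_{H^\ell(B;\X^N)}\le C\mu$ by induction. In particular, $W^n$ and $DW^n$ are uniformly small. Subtracting consecutive equations and using \eqref{lin} in $L^2$ gives
\[\|W^{n+1}-W^n\|_{L^2(B;\X^N)}\le C\mu\|W^n-W^{n-1}\|_{L^2(B;\X^N)}.\]
The limit belongs to $H^\ell$ and solves \eqref{inv}. Applying \eqref{lin} to each component gives \eqref{West}. Every iterate is equivariant, and hence so is the limit.
\end{proof}

The last tool is Katok's horseshoe theorem, which Lian and Young extended to flows. In dimension three, the hyperbolic measure that it requires is supplied by the variational principle and Ruelle's inequality.

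\begin{lemma}[\cite{Ka,LY}]\label{katok}
Suppose that a smooth flow on a three-dimensional manifold has positive topological entropy on a compact invariant set without rest points. Then it has a hyperbolic periodic orbit with a transverse homoclinic orbit.
\end{lemma}

\section{Spinning cores}\label{sec3}

We use two small parameters $\mu,\varepsilon$ and a large angular velocity $\Lambda$:
\begin{equation}\label{par}
0<\varepsilon\le\mu^4,\qquad \Lambda=\frac1{\mu\varepsilon^2}.
\end{equation}
There are two kinds of cores, each with a radius $r$ and a parameter $\gamma$.
\begin{itemize}
\item A \emph{vortex} of circulation $\kappa$ has $r=\varepsilon$ and $\gamma=\mu\kappa/(2\pi)$.
\item An \emph{eddy} has $r=\varepsilon^2$ and $\gamma=\kappa=0$.
\end{itemize}
We put $\nu=1/(\Lambda r)$. Thus $\nu=\mu\varepsilon$ for a vortex and $\nu=\mu$ for an eddy.

\subsection{Contour dynamics}

Core $j$ is a small disk $D_j$ of area $\pi r_j^2$ near a base point $X_j$. Its boundary is parametrized counterclockwise by $Z_j:\T\to M$. It carries the measure
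\begin{equation}\label{core}
\omega_j=\Lambda\big(2\chi_{D_j}\,d\sigma+(\gamma_j-1)r_j^2\,(Z_j)_*d\theta\big),
\end{equation}
whose mass is $\kappa_j$. Given disjoint cores and $\eta\in\mathfrak h$, set $\omega=\sum\omega_j-\bar\omega\,d\sigma$ and
\begin{equation}\label{vel}
u=J\nabla\mathcal G\omega+h,\qquad \langle h,\alpha\rangle=\langle\eta,\alpha\rangle+\sum_j\int\psi_{\alpha,X_j}\,d\omega_j\quad\forall\,\alpha\in\mathfrak h.
\end{equation}
Let $\bar u$ be equal to $u$ off the curves, and to the mean of its two traces on them.

\begin{lemma}\label{contour}
Suppose that $Z_j$ is $C^2$ in time with values in $H^5$, that $X_j$ and $\eta$ are $C^1$, and that
\begin{gather}
\partial_tZ_j+\Lambda c_j(t)\,\partial_\theta Z_j=\bar u(Z_j),\label{BR}\\
\langle\dot\eta,\alpha\rangle=\sum_j\kappa_jJ\dot X_j\cdot\alpha(X_j)-\bar\omega\langle Jh,\alpha\rangle\qquad\forall\,\alpha\in\mathfrak h,\label{eta}
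\end{gather}
for some real functions $c_j$. Then $u$ is a piecewise classical solution. Moreover, \eqref{eta} remains true if other base points near the cores are used, with $\eta$ redefined by \eqref{vel}.
\end{lemma}

\begin{proof}
By classical potential theory, $u$ is $C^1$ up to each side of the curves, and its normal component is continuous. Across a curve with normal $n$, the jump of $(u\otimes u)n-\frac12|u|^2n$ is $-J\bar u$ times the strength of the sheet. Hence, in distributions,
\[\operatorname{div}(u\otimes u)=\tfrac12\nabla|u|^2-(J\bar u)\,\omega.\]
We must therefore show that $\partial_tu-(J\bar u)\omega$ is a gradient. Its curl is $\partial_t\omega+\operatorname{div}(\bar u\omega)$. This vanishes, since by \eqref{BR} every term in \eqref{core} is transported by $\bar u$. Its harmonic part vanishes if and only if
\begin{equation}\label{harm}
\langle\dot h,\alpha\rangle=\sum_j\int J\bar u\cdot\alpha\,d\omega_j-\bar\omega\langle Jh,\alpha\rangle\qquad\forall\,\alpha\in\mathfrak h.
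\end{equation}
For any choice of base points,
\[\frac d{dt}\int\psi_{\alpha,X_j}\,d\omega_j=\int J\bar u\cdot\alpha\,d\omega_j-\kappa_jJ\dot X_j\cdot\alpha(X_j),\]
so \eqref{harm} is equivalent to \eqref{eta}.

Thus $u$ is a weak solution. As the curves move with the normal velocity, $\partial_tu+\operatorname{div}(u\otimes u)$ has no singular part. So the pressure is Lipschitz in space.
\end{proof}

\subsection{A core in the plane}

Let $Y=\tau(1+w)$, with $w$ small in $H^5$, and let $D_Y\subset\C$ be the interior of this curve. Put $\omega_Y=2\chi_{D_Y}dA+(\gamma-1)Y_*d\theta$. The mean velocity, the first moment and the energy are
\begin{gather*}
\mathcal U[Y](\theta)=\frac i{2\pi}\,\mathrm{p.v.}\!\int\frac{d\omega_Y(\zeta)}{\overline{Y(\theta)-\zeta}},\qquad \m[Y]=\int\zeta\,d\omega_Y,\\
\mathcal E[Y]=-\frac1{4\pi}\iint\ln|\zeta-\zeta'|\,d\omega_Y\,d\omega_Y.
\end{gather*}

\begin{lemma}\label{plane}
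\leavevmode
\begin{itemize}
\item[(i)] $\mathcal U[Y]\in H^4$, $\m[Y]$ and $\mathcal E[Y]$ are smooth in $Y$. Replacing $dA$ by $\rho_e(r\zeta)dA$ changes each of them by $r^2$ times a map of $(e,Y)$ with uniformly bounded derivatives of every order.
\item[(ii)] With $L$ given by \eqref{Lm} for all $m\ge1$, the modes $m\ne0$ of $\tau^{-1}\big(\mathcal U[Y]-\frac12\partial_\theta Y\big)$ are those of $Lw$, up to a smooth remainder of size $O(\|w\|^2+|\gamma|\|w\|)$. Also, $\mathcal U[\tau]=\frac i2(1+\gamma)\tau$.
\item[(iii)] The differential $\m'$ of $\m$ at $Y$ vanishes on $\mathcal U[Y]$ and on $\partial_\theta Y$. If $V\in\C$ and $S$ is a real-linear map of $\C$ with trace zero, then
\[\m'(V+SY)=\big(2|D_Y|+2\pi(\gamma-1)\big)V+S\m[Y].\]
\item[(iv)] The circle $Y=\tau$ is a critical point of $\mathcal E$ on $\{|D_Y|=\pi\}$. In the direction $w=w_1\tau$, the quadratic term of $\mathcal E$ on this set is $\pi(1-\gamma)^2|w_1|^2$.
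\end{itemize}
\end{lemma}

\begin{proof}
(i) The sheet contributes a multiple of $\overline{\mathcal C[Y]1}$ to $\mathcal U$. If $\partial_{\bar\zeta}\Psi=\rho_e(r\zeta)$, the Cauchy--Pompeiu formula gives
\[\frac1\pi\int_{D_Y}\frac{\rho_e(r\zeta)\,dA}{Y-\zeta}=\frac1{2\pi i}\Big(\mathcal C[Y]\big(\Psi(Y)Y_\theta\big)-\Psi(Y)\,\mathcal C[Y]Y_\theta\Big).\]
On $|\zeta|\le2$ we may take $\Psi=\bar\zeta+r^2\Psi_1$, where all derivatives of $\Psi_1$ in $(e,\zeta)$ are uniformly bounded. Lemma \ref{cauchy} now applies.

For $\m$ and $\mathcal E$, parametrize $D_Y$ by the harmonic extension of $Y$ to the unit disk. Its difference quotient is near $1$ in $L^\infty$ and is linear in $Y$, which gives the assertion.

(ii) Direct integration gives $\mathcal C[\tau]1=\pi/\tau$ and
\[\frac1{2\pi}\,\mathrm{p.v.}\!\int_\T\frac{\tau^{m+1}-\tau'^{\,m+1}}{(\tau-\tau')^2}\,d\theta'=-\frac{|m|-1}2\,\tau^{m-1}.\]
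For $y\in D_Y$, to first order in $w$,
\[\frac1\pi\int_{D_Y}\frac{dA}{y-\zeta}=\bar y+\frac1\pi\int_\T\frac{\operatorname{Re}w(\theta')}{y-\tau'}\,d\theta'=\bar y-\sum_{m\ge1}(w_m+\overline{w_{-m}})\,y^{m-1}.\]
Therefore, up to quadratic terms,
\[\tau^{-1}\mathcal U[Y]=\frac i2(1+\gamma)+\frac i2(\gamma-1)\sum_m(|m|-1)\overline{w_m}\,\tau^{-m}+iw-i\sum_{m\ge1}(\overline{w_m}+w_{-m})\tau^{-m}.\]
Subtract $\frac12\tau^{-1}\partial_\theta Y=\frac i2+\frac i2\sum(m+1)w_m\tau^m$ and put $\gamma=0$. For $m\ge1$, the coefficients of $\tau^m$ and $\tau^{-m}$ become
\[-\frac i2(m-1)(w_m+\overline{w_{-m}}),\qquad \frac i2\big((m-1)w_{-m}-(m+1)\overline{w_m}\big).\]
This is \eqref{Lm}.

(iii) The measure $\omega_Y$ is unchanged by a shift of $\theta$. If the curve moves with a divergence-free field $y$, taking mean values on the curve, then $\m$ changes at the rate $\int y\,d\omega_Y$. For the field induced by $\omega_Y$ this integral is zero, since the kernel is antisymmetric. The choice $y=V+S\zeta$ gives the last formula.

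(iv) The energy is invariant under rotations and under shifts of $\theta$. So its differential at $\tau$ depends only on $\operatorname{Re}w_0$, which vanishes on the tangent space of the constraint.

By translation invariance, we may compute the quadratic term in the direction $w_1\tau-\overline{w_1\tau}$ instead. This direction is tangent to the family of reparametrizations $\theta\mapsto\theta+2\operatorname{Im}(w_1\tau)$ of the unit circle. These change the density of the sheet by a function of mean zero, equal to $-2(\gamma-1)\operatorname{Re}(w_1\tau)$ to first order. The unperturbed potential is constant on the circle. The result now follows from $-\iint\ln|\tau-\tau'|\cos\theta\cos\theta'\,d\theta\,d\theta'=\pi^2$.
\end{proof}

\subsection{Equations in moving charts}

We describe each core by a frame $e$ at its base point $X$ and a shape $Y=\tau(1+w)$, so that $Z=\varphi_e(rY)$. We normalize by
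\begin{equation}\label{norm}
w_{-1}=0,\qquad \operatorname{Im}w_0=0,\qquad \int_{D_Y}\rho_e(r\zeta)\,dA=\pi.
\end{equation}
The first condition locates $X$, the second fixes the origin of $\theta$, and the third fixes the area. As coordinates we take $e$ and
\[p=\frac{-i\,\m[Y]}{2\pi\mu}\in\C,\qquad v=\frac1\mu\sum_{|m|\ge2}w_m\tau^m\in\X.\]
To first order, $|D_Y|=\pi+2\pi w_0$ and $\m[Y]=2\pi\overline{w_1}$. The implicit function theorem therefore determines $w_0$ and $w_1$ from $(e,p,v)$, and
\begin{equation}\label{low}
w_0=O(\mu^2),\qquad \overline{w_1}=i\mu p+O(\mu^2).
\end{equation}

From now on, $\xi=((e_j,p_j)_j,\eta)$ ranges over a fixed compact set on which the $X_j$ are distinct, and $\|v\|\le2$. The symbol $O(a)$ denotes a smooth function of $(\xi,v)$ whose derivatives of each order are bounded by a constant times $a$. The constant may depend on the order, but not on $\mu$ or $\varepsilon$. Functions of $\theta$ are measured in $H^4$, and functions of the chart variable in $C^n$ for every $n$. For example, if $\phi$ is smooth, then
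\begin{equation}\label{test}
\int\phi\,d\omega_j=\kappa_j\phi(X_j)+O(\Lambda r_j^3).
\end{equation}
Here $\Lambda r^3=\varepsilon/\mu$ for a vortex and $\Lambda r^3=\varepsilon^4/\mu$ for an eddy.

In the chart $\varphi_{e_j}$, let $b_j(z)$ be what remains of $u$ after removing the field that $\omega_j$ induces through the kernel $-\frac1{2\pi}\ln|z-z'|$. This is a smooth divergence-free field near $0$. Since $\nabla\rho_{e_j}(0)=0$, the matrix $Db_j(0)$ has trace zero. By \eqref{test},
\begin{equation}\label{bj}
b_j=\eta+\sum_{i\ne j}\kappa_iJ\nabla G(\cdot,X_i)+\kappa_jJ\nabla G_{e_j}(\cdot,0)+O(\varepsilon/\mu).
\end{equation}

\begin{proposition}\label{prop}
In the fast time $s=\Lambda t$ there is a system of the form \eqref{sys}, with $f,g=O(1)$, each of whose solutions with $v\in C^2(I;\X^N)$ gives a piecewise classical solution. Along it the frames are parallel and $dX_j/ds=r_jV_je_j$, where
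\begin{gather}
V_j=\nu_jb_j(0)+\mu p_j+O(\mu^2),\label{V}\\
\frac{d\m_j}{ds}=2\pi\gamma_j\big(\nu_jb_j(0)-V_j\big)+\Lambda^{-1}Db_j(0)\,\m_j+O(r_j^2).\label{mom}
\end{gather}
\end{proposition}

\begin{proof}
We omit the index $j$. Let $e$ be parallel, with $dX/ds=rVe$. By Lemmas \ref{chart} and \ref{plane}(i), equation \eqref{BR} takes the form
\begin{equation}\label{Yeq}
\partial_sY=\mathcal U[Y]-c\,\partial_\theta Y-V+\nu\,b(rY)+O(r^2)+O(r^2)V.
\end{equation}
Moreover, $\nu b(rY)=\nu b(0)+\Lambda^{-1}Db(0)Y+O(\nu r^2)$.

We choose $V\in\C$ and $c\in\R$ so that the right side of \eqref{Yeq} preserves the first two conditions in \eqref{norm}. This is a linear system, invertible because the constant mode of $\partial_\theta Y$ is $0$ and its first mode is $i(1+w_0)$. Lemma \ref{plane}(ii) gives
\[c=\tfrac12+O(\mu),\qquad V=\nu b(0)-i\,\overline{w_1}+O(\mu^2).\]
Together with \eqref{low}, this proves \eqref{V}. The third condition in \eqref{norm} is preserved automatically, since $\bar u$ has no flux through the curve.

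Divide \eqref{Yeq} by $\tau$ and keep the modes $|m|\ge2$. The terms which are constant in $\theta$ or multiples of $\tau$ drop out, and Lemma \ref{plane}(ii) gives $\mu\,\partial_sv=\mu Lv+O(\mu^2)$. Next, apply $\m'$ to \eqref{Yeq}. Lemma \ref{plane}(iii) and $|D_Y|=\pi+O(r^2)$ give \eqref{mom}. In particular, $dp/ds=O(\mu)$. The frames and, by \eqref{eta}, the field $\eta$ also move at the rate $O(\mu)$. These equations form the system \eqref{sys}.

Conversely, take a solution of this system and define $Y$ from $(e,p,v)$. The two sides of \eqref{Yeq} then give the same rate of change to $v$, to $\m$, and to the three quantities in \eqref{norm}. These rates determine $\partial_sY$, by the invertibility used for \eqref{low}. So \eqref{Yeq} holds, and Lemma \ref{contour} applies.
\end{proof}

We shall also need the singular part of the energy of a core. Suppose that $v=W(\xi)$, with $W=O(\mu)$ in $C^k$. Rescaling, and using Lemma \ref{plane}(i),(iv) and \eqref{low}, we find
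\begin{equation}\label{self}
-\frac1{4\pi}\iint\ln|z-z'|\,d\omega_j\,d\omega_j=\mathrm{const}+(\mu\Lambda r_j^2)^2\big(\pi|p_j|^2+O(\mu)\big)\quad\text{in }C^k.
\end{equation}
The constant depends on $\mu$ and $\varepsilon$, but not on $\xi$. The factor $\mu\Lambda r^2$ equals $1$ for a vortex and $\varepsilon^2$ for an eddy.

\section{Exact reduction}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thmr}]
We take $\varepsilon=\mu^4$ and let $\mu$ be small.

\emph{Step 1. Symmetric configurations.}
Place a vortex of circulation $\kappa_a$ at each $a\in A$, and an eddy at each point of a $\Gamma$-orbit in $M\setminus A$. We consider only $\Gamma$-invariant configurations with $\eta=0$.

The stabilizer of $a$ acts in the chart as a group of rotations of order $n\ge2$. So the function $w$ of the vortex at $a$ has only modes divisible by $n$, and \eqref{Yeq} respects this symmetry. Hence $p_a=0$ and $V_a=0$, and the frame at $a$ is constant. Since $\bar\omega=0$ and the eddies have no circulation, $\eta=0$ solves \eqref{eta}.

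The remaining unknowns are a frame $e$ over $Q$, the variables $p$ and $v_0$ of the eddy, and the shapes $v_A$ of the vortices, one for each orbit in $A$. Proposition \ref{prop} restricts to these unknowns, with $\xi=(e,p)$.

\emph{Step 2. The invariant manifold.}
By \eqref{test}, the eddies contribute $O(\varepsilon^4/\mu)$ to $b_a$. Since $\nu_a=\mu\varepsilon$, they contribute $O(\varepsilon^5)$ to \eqref{Yeq} for a vortex. Thus
\[\frac{dv_A}{ds}=Lv_A+\mu g^0(v_A)+O(\varepsilon^5/\mu),\]
where $g^0=O(1)$ is obtained by deleting the eddies and depends only on $v_A$. The contraction principle gives a solution $v^*=O(\mu)$ of $Lv^*+\mu g^0(v^*)=0$. We use $v_A-v^*$ as the new unknown.

To $\xi$ we associate the point $(x,q)=(X,pe+u_*(X))\in TQ$. Multiply $f$ and $g$ by a compactly supported function of $(x,q)$ which equals $1$ near $\overline U$. Apply Lemma \ref{graph}, with $\ell$ so large that $H^\ell\subset C^k$. We obtain an invariant graph $(v_0,v_A-v^*)=(W_0,W_A)(\xi)$ of size $O(\mu)$ in $C^k$. Furthermore, \eqref{West} gives
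\[\|W_A\|_{H^\ell}\le C\mu\|W_A\|_{H^\ell}+C\varepsilon^5/\mu.\]
Therefore
\begin{equation}\label{pinned}
\|W_A\|_{C^k}\le C\varepsilon^5/\mu.
\end{equation}

Rotating $e$ by an angle $\beta$, and replacing $(p,v_0)$ by $(e^{-i\beta}p,v_0(\cdot+\beta))$, is a symmetry of the system and leaves $u$ unchanged. By equivariance, the velocity field on the graph depends only on $(x,q)$. We call it $\iota(x,q)$. The motion on the graph, in the time $t$, descends to a $C^k$ vector field $F$ on $U$. Assertion (ii) follows from Proposition \ref{prop}, and (iii) holds for small $\mu$. In the next two steps, all remainders are measured in $C^k(U)$.

\emph{Step 3. The vector field.}
For the eddy, \eqref{bj} gives $b=u_*+O(\varepsilon/\mu)$. Since $\Lambda r=1/\mu$, formula \eqref{V} becomes
\[\dot x=u_*(x)+p+O(\mu),\]
where we identify $p$ with the vector $pe$. In \eqref{mom} we have $\gamma=0$, $\m=2\pi i\mu p$, and $\Lambda r^2/\mu=\varepsilon^2/\mu^2$. Conjugation by a rotation through $\pi/2$ takes a matrix $S$ of trace zero to $-S^T$. Since the frame is parallel, it follows that
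\[\frac{Dp}{dt}=-(\nabla u_*)^Tp+O(\mu).\]
The field $u_*$ is irrotational, so $\nabla u_*$ is symmetric. For $q=p+u_*$ we obtain
\[\dot x=q+O(\mu),\qquad \frac{Dq}{dt}=\nabla_{u_*}u_*+O(\mu)=\frac12\nabla|u_*|^2+O(\mu).\]
This is the required estimate for $F$.

\emph{Step 4. The first integral.}
Split \eqref{vel} as $u=u_A+u_B$, where $u_A$ is induced by the vortices and $u_B$ by the eddies. The energy $E(u_A)$ is a constant plus a function of $v_A$ of size $O(\mu^{-2})$. By \eqref{pinned},
\[E(u_A)=\mathrm{const}+O(\varepsilon^5/\mu^3)=\mathrm{const}+O(\mu\varepsilon^4).\]
By \eqref{test}, the part of $E(u_B)$ with a smooth kernel, including the harmonic part, is $O(\varepsilon^8/\mu^2)$. So \eqref{self} gives
\[E(u_B)=\mathrm{const}+|\Gamma|\,\varepsilon^4\big(\pi|p|^2+O(\mu)\big).\]
Finally, let $\psi$ be a stream function of $u_A$ near one eddy, and let $\omega_0$ be the vorticity of that eddy. By \eqref{vel} and Taylor's formula,
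\begin{align*}
\langle u_A,u_B\rangle=|\Gamma|\int\psi\,d\omega_0&=|\Gamma|\,\Lambda r^3\big(\nabla\psi(X)\cdot\m+O(r)\big)\\
&=|\Gamma|\,\varepsilon^4\big(2\pi\,u_*\cdot p+O(\mu)\big).
\end{align*}
Since $\frac12|p|^2+u_*\cdot p=H(x,q)$, the sum of these three terms is
\[E(\iota(x,q))=\mathrm{const}+2\pi|\Gamma|\,\varepsilon^4\,\widetilde H(x,q),\qquad \widetilde H=H+O(\mu).\]
Piecewise classical solutions conserve $E$. Hence $\widetilde H$ is a first integral of $F$, and (i) is proved.

\emph{Step 5. The embedding.}
For fixed $\mu$, the fields $\iota(x,q)$ are uniformly bounded, and they depend continuously on $(x,q)$ off the curves. So $\iota$ is continuous into $L^2$.

The field $\iota(x,q)$ determines its vorticity, and hence the curve $Z$ of each eddy up to a shift of $\theta$. By \eqref{norm}, the base point satisfies $\int\varphi_e^{-1}(Z)\,d\theta=0$. Only one point within distance $O(r)$ of the curve has this property. Indeed, moving the base point to $\varphi_e(z_0)$ changes the integral, up to a rotation, by $-2\pi z_0+O(r|z_0|)$. Thus $x$ is determined, and then so are $p$ and $q$. This proves that $\iota$ is injective.
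\end{proof}

\section{Chaos}\label{sec5}

We first find chaos in the model \eqref{newton} on the sphere and on flat tori. On the unit sphere in $\R^3$, let $\Gamma$ consist of the identity and the three half-turns about the coordinate axes. Then $A$ consists of three pairs of antipodal points, to which we assign the circulations $1,1,-2$. On a flat torus, let $\Gamma=\{\pm\mathrm{id}\}$. Then $A$ has four points, to which we assign $1,1,-1,-1$.

The next lemma is an instance of a known mechanism for strongly singular potentials; see Bolotin and Kozlov \cite{BoK}.

\begin{lemma}\label{model}
In both cases, the flow \eqref{newton} on $\{H=1/2\}\subset TQ$ has a hyperbolic periodic orbit with a transverse homoclinic orbit.
\end{lemma}

\begin{proof}
By the Maupertuis principle, the flow is a time change of the geodesic flow of the Jacobi metric. This metric is $1+|u_*|^2$ times the given one. It is complete on $M\setminus A$, because $|u_*|\ge c/d(\cdot,a)$ near each $a\in A$.

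On the sphere, choose three disjoint disks, each containing two points of $A$. On the torus, choose one disk containing all four points. The complement of these disks has Euler characteristic $-1$. Its boundary curves are essential in $M\setminus A$, pairwise non-homotopic, and not homotopic into a puncture. Hence every loop homotopic to one of them meets a fixed compact set. By completeness, each of their classes contains a shortest closed geodesic.

Shortest representatives of disjoint, non-homotopic, essential simple curves on an oriented surface are simple and disjoint \cite{FHS}. They are then isotopic to the original system of curves. So they bound a compact surface $\Sigma\subset M\setminus A$ with geodesic boundary, whose fundamental group is free of rank two.

Since the boundary is geodesic, every nontrivial free homotopy class of $\Sigma$ contains a closed geodesic lying in $\Sigma$. Its length is at most a constant times the word length of the class. Thus the number of classes containing a closed geodesic of length at most $T$ grows exponentially in $T$. Two such geodesics are homotopic if their lengths are close and they stay close on $[0,T]$. Hence the geodesic flow has positive entropy on the compact set of orbits that remain in $\Sigma$.

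Passing to the quotient by the finite group $\Gamma$ preserves entropy. Lemma \ref{katok} now gives the two orbits for the geodesic flow on $Q$. A time change preserves their hyperbolicity and transversality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmc}]
(i) For the sphere and for flat tori, use Lemma \ref{model}. In the remaining case, take $\Gamma$ trivial and apply Lemma \ref{katok} to the geodesic flow. In all cases, the regular level $\{H=1/2\}$ contains a hyperbolic periodic orbit and a transverse homoclinic orbit. Their union is compact. Let $U$ be a relatively compact neighborhood of it in $TQ$, and apply Theorem \ref{thmr} with $k=3$ and $\delta$ small.

Near these orbits, $\{\widetilde H=1/2\}$ is a $C^3$-small graph over $\{H=1/2\}$, and $F$ is tangent to it. On this level, $F$ is therefore a $C^1$-small perturbation of \eqref{newton}. The periodic orbit and the transverse homoclinic orbit persist. By the Birkhoff--Smale theorem \cite{KH}, the flow of $F$ has a compact invariant set on which it is a suspension of the full shift on two symbols. On this compact set, $\iota$ is a homeomorphism onto its image. The image is the required Euler subsystem.

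(ii) Take $\Gamma$ trivial and $U=\{1/2<|q|<2\}$. Now the whole level $\{\widetilde H=1/2\}$ is a small graph over the unit tangent bundle, on which the geodesic flow is Anosov. A $C^1$-small perturbation of an Anosov flow is Anosov. It is also orbit equivalent to the original flow, by a homeomorphism close to the identity \cite{KH}. Apply $\iota$, and use Theorem \ref{thmr}(iii) to locate the vorticity.
\end{proof}

\section{Point vortices for all time}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thmd}]
We use $N$ vortices and no eddies. Here $\mu$ will be fixed, and $\varepsilon\le\mu^4$ is arbitrary.

\emph{Step 1. Existence.}
Put $\mathcal H_0=\mathcal H(x^0,h^0)$. By decreasing $d_0$, we may assume that the initial points are more than $d_0$ apart. If the circulations have one sign, then $\mathcal H\to+\infty$ at collisions. In that case we choose $d_0$ so small that
\begin{equation}\label{barrier}
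\mathcal H(X,\eta)>\mathcal H_0+2\qquad\text{whenever }\min_{i\ne j}d(X_i,X_j)\le d_0.
\end{equation}
For arbitrary signs, consider the set
\[\mathcal O=\Big\{\xi:\ \min_{i\ne j}d(X_i,X_j)>\frac{d_0}2,\quad \mathcal H(X,\eta)+\pi\sum_j|p_j|^2<\mathcal H_0+2\Big\}.\]
Its closure is compact. Multiply $f$ and $g$ in Proposition \ref{prop} by a cutoff which equals $1$ near $\overline{\mathcal O}$, and apply Lemma \ref{graph} with $H^\ell\subset C^2$.

Take the orbit on the invariant graph with $X(0)=x^0$, $\eta(0)=h^0$ and $p(0)=0$. Let $I$ be the maximal open interval containing $0$ on which it stays in $\mathcal O$. On $I$ it gives a piecewise classical solution.

Each $\omega_j$ has total variation $O(1/\mu)$. By \eqref{test}, the part of $E(u)$ with a smooth kernel, including the harmonic part, is $\mathcal H(X,\eta)+O(\varepsilon/\mu^2)$. Here we used $G_e(0,0)=R(X)$. Adding \eqref{self}, we obtain
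\[E(u)=\mathrm{const}+\mathcal H(X,\eta)+\pi\sum_j|p_j|^2+O(\mu)\qquad\text{on }\overline{\mathcal O}.\]
Now fix $\mu$ so small that the remainder is at most $1/2$. Conservation of energy gives
\[\mathcal H(X,\eta)+\pi\sum_j|p_j|^2\le\mathcal H_0+1\qquad\text{on }I.\]
So $I$ can only end when the distance between two base points reaches $d_0/2$. For circulations of one sign this is excluded by \eqref{barrier}, and $I=\R$.

\emph{Step 2. The law of motion.}
From now on the constants may depend on $\mu$. The base points oscillate rapidly, so we replace them by the centers of vorticity
\[x_j=\varphi_{e_j}\Big(\frac{\varepsilon\,\m_j}{2\pi\gamma_j}\Big).\]
Then $d(x_j,X_j)\le C\varepsilon$ and $x_j(0)=x_j^0$. By Lemma \ref{chart}(iii) and \eqref{mom}, the velocity of $x_j$, read in the chart, is
\[\Lambda\varepsilon\Big(V_j+\frac1{2\pi\gamma_j}\frac{d\m_j}{ds}+O(\varepsilon^2)\Big)=\Lambda\varepsilon\big(\nu_jb_j(0)+O(\varepsilon^2)\big)=b_j(0)+O(\varepsilon).\]

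Let $\tilde h$ be the field $\eta$ in \eqref{vel} that corresponds to the base points $x_j$. Then $\tilde h(0)=h^0$, and both $\tilde h-\eta$ and $\tilde h-h$ are $O(\varepsilon)$. Formula \eqref{bj} and Lemma \ref{chart}(iv) now give the first equation in \eqref{pv}, with error $O(\varepsilon)$. The second equation, with the same error, follows from the last assertion of Lemma \ref{contour}.

This proves (iii). Assertions (i) and (ii) follow from \eqref{core} and the definition of $\mathcal O$. All bounds depend only on the compact set $\overline{\mathcal O}$, so they are uniform for $t\in I$.
\end{proof}

\end{document}
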